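# Weil representations of $p$-divisible groups and a local construction of supersingular representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p>2$ and let $F/\mathbb Q_p$ be any finite extension. To every semisimple two-dimensional mod $p$ Galois representation of $F$ we attach, by an explicit local formula, an admissible representation of $\mathrm{GL}_2(F)$ of Gelfand–Kirillov dimension $[F:\mathbb Q_p]$. It contains all the predicted Serre weights in the irreducible case, and the regular ones in the reducible case. Under explicit hypotheses we compute its extensions with principal series in all degrees. The same method gives a local construction of irreducible admissible supersingular representations of $\mathrm{GL}_r(D)$, for every $r\ge2$ and every $p$-adic division algebra $D\ne\mathbb Q_p$.

## 1. Introduction

Throughout, $p>2$ and $k=\overline{\mathbb F}_p$. The field $F$ has degree $d=ef$ over $\mathbb Q_p$, uniformizer $\varpi$, residue field $\mathbb F_q$ and absolute Galois group $G_F$. Class field theory sends uniformizers to geometric Frobenius elements, and $\varepsilon$ is the mod $p$ cyclotomic character. Representations are smooth and over $k$, and Ext groups are taken among smooth representations.

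An admissible representation $\pi$ of $\mathrm{GL}_r(D)$ has *Gelfand–Kirillov (GK) dimension* $\gamma$ if its invariants under $1+p^jM_r(O_D)$ have dimension $\asymp p^{j\gamma}$.

### 1.1. What was known

Hauseux [Ha1, Ha2] computed extensions between principal series, to understand how they fit together in a mod $p$ Langlands correspondence. For $F\neq\mathbb Q_p$ he found that distinct principal series have no extensions. The missing links should be supersingular. For $F$ unramified and $\rho=\chi_1\oplus\chi_2$ generic, Breuil and Paškūnas [BP] predict two principal series and $d-1$ supersingular constituents.

The basic problem is to construct these constituents, and the representation attached to an irreducible $\rho$, from $\rho$ alone. For $F=\mathbb Q_p$ this was done by Breuil [Br]. For $F\ne\mathbb Q_p$, the best results I know are the following.

* Paškūnas [Pa] and Breuil–Paškūnas [BP] construct admissible supersingular representations of $\mathrm{GL}_2(F)$ from diagrams. The construction involves choices not determined by $\rho$ and does not control the GK dimension.
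* For $F$ unramified and $\rho$ generic, the representations in the cohomology of Shimura curves have GK dimension $d$ [BHHMS1, HW], and much of their structure is known [BHHMS2]. They are not known to depend only on $\rho$.
* For $F=\mathbb Q_{p^2}$, the recent paper [B+] attaches to $\rho$, by a local perfectoid construction, a smooth representation of the mirabolic subgroup. It is not known to extend to $\mathrm{GL}_2(F)$.
* In higher rank, admissible supersingular representations exist by [HKV], whose proof uses global input.

### 1.2. Results

Let $H$ be a connected $p$-divisible group over $k$, with coordinates $x_1,\dots,x_m$. Its universal cover is $\tilde H=\operatorname{Spf}A_H$, where $A_H=k[[x_1^{1/p^\infty},\dots,x_m^{1/p^\infty}]]$. Quasi-isogenies of $H$ act, by $\phi\mapsto\phi\circ g^{-1}$, on the local cohomology
$$\mathcal S(\tilde H)=H^m_{(x)}(A_H)=\bigoplus_{i_1,\dots,i_m\in\mathbb Z[1/p]_{>0}}k\,x_1^{-i_1}\cdots x_m^{-i_m}.$$

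Let $D\neq\mathbb Q_p$ be a central division algebra over $F$ of dimension $s^2$. By the Dieudonné–Manin classification there is an isoclinic $H$ with an $O_D$-action, of height $ds$ and of some dimension $n$ with $0<n<ds$. If $D=F$, each such $n$ gives one isogeny class $H_n$. For a character $\chi$ of $F^\times$, put
$$V=\mathcal S(\tilde H^r),\qquad \bar V=V/(\varpi-\chi(\varpi))V,$$
$$\Theta_H(\chi)=\{v\in\bar V: uv=\chi(u)v\text{ for all }u\in O_F^\times\}.$$

**Theorem A.** *Let $r\ge2$. The representation $\Theta_H(\chi)$ of $G=\mathrm{GL}_r(D)$ is admissible, with central character $\chi$ and GK dimension $(rs-1)d$. All its irreducible subrepresentations are supersingular, provided that $\chi\varepsilon^{-1}$ is ramified when $G=\mathrm{GL}_2(F)$.*

Thus for $F\ne\mathbb Q_p$, the group $\mathrm{GL}_r(F)$ has irreducible admissible supersingular representations of GK dimension at most $(r-1)d$. Principal series have dimension $r(r-1)d/2$.

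Now let $G=\mathrm{GL}_2(F)$, with upper triangular Borel subgroup $B=TN$. For $\rho=\chi_1\oplus\chi_2$, define $\Pi(\rho)=\pi_0\oplus\dots\oplus\pi_d$ by
$$\pi_0=\operatorname{Ind}_B^G(\chi_1\otimes\chi_2\varepsilon^{-1}),\qquad \pi_d=\operatorname{Ind}_B^G(\chi_2\otimes\chi_1\varepsilon^{-1}),$$
$$\pi_n=\Theta_{H_n}(\chi_1\chi_2^{-1}\varepsilon)\otimes(\chi_2\varepsilon^{-1}\circ\det)\qquad(0<n<d).$$
For irreducible $\rho$ we define $\Pi(\rho)$ in §7.1, using a Weil representation on $\mathcal S(\tilde{\mathcal E})$ with $\mathcal E$ of slope $1/2$. Let $W(\rho)$ be the set of Serre weights of Buzzard–Diamond–Jarvis and Schein, recalled in §7.3.

**Theorem B.** *Let $\rho:G_F\to\mathrm{GL}_2(k)$ be continuous and semisimple.*

1. *$\Pi(\rho)$ is admissible, with central character $\varepsilon^{-1}\det\rho$ and GK dimension $d$.*
2. *Let $\rho$ be irreducible. Every weight in $W(\rho)$ embeds in $\Pi(\rho)$, and every irreducible subrepresentation of $\Pi(\rho)$ is supersingular. If $F(\zeta_p)/F$ is not unramified quadratic, then all derived ordinary parts of $\Pi(\rho)$ vanish, and $\operatorname{Ext}^*_G(\Pi(\rho),\pi)=0$ for every principal series $\pi$.*
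3. *Let $\rho=\chi_1\oplus\chi_2$. Every weight in $W(\rho)$ whose symmetric powers all have degree in $[1,p-2]$ embeds in $\Pi(\rho)$. If $\chi_1/\chi_2$ is ramified, every irreducible subrepresentation of $\pi_n$, for $0<n<d$, is supersingular.*
4. *Suppose that $p>2d$ and $\chi_1/\chi_2\notin\{1,\varepsilon^{\pm1}\}$. For $0<n<d$ and all $i$,*
$$\dim\operatorname{Ext}^i_G(\pi_n,\pi_0)=\binom dn\binom{2d+2}{i-n},\qquad \dim\operatorname{Ext}^i_G(\pi_n,\pi_d)=\binom dn\binom{2d+2}{i-d+n},$$
*and $\operatorname{Ext}^*_G(\pi_n,\pi)=0$ for every other principal series $\pi$.*

I do not prove that these representations are irreducible, that their socles contain no further weights, or that they occur in the cohomology of Shimura curves. I expect all three for generic $\rho$, with irreducibility applying to each $\pi_n$ in the split case.

**Sources of the method.** The mod $p$ Weil representation of a $p$-divisible group is due to Shin [Sh], building on Mumford and Moret-Bailly. Shin proposed using it for a mod $p$ theta correspondence. Section 7 imitates the classical construction of dihedral representations by Weil and Jacquet–Langlands. The $\pi_n$ were suggested by Laumon's geometric Eisenstein series. The main new ingredients are the finiteness theorems of §4, inspired by the lattice method of Howe and Waldspurger, and the computations of §§5–8.

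## 2. Universal covers

Except for $\mu_{p^\infty}$, all $p$-divisible groups below are connected and have connected duals. Since $[p]$ factors through Frobenius, $[p]^*x_i\in(x)^p$.

The universal cover $\tilde H=\varprojlim_pH$ contains the Tate module $TH=\operatorname{Spec}A_H/(x)$, and $\tilde H/TH=H$ [SW, §3]. Let $\psi:\tilde\mu_{p^\infty}\to\mu_{p^\infty}$ be the projection. Cartier duality gives a $\mathbb Q_p$-bilinear pairing
$$\tilde H\times\tilde H^\vee\to\tilde\mu_{p^\infty},\qquad(y,\xi)\mapsto\xi(y).$$
After composition with $\psi$, the subgroups $TH$ and $TH^\vee$ are exact annihilators of each other.

A *geometric point* of $\tilde H$ is a continuous $k$-algebra map $A_H\to O_C$, with $C$ a complete algebraically closed nonarchimedean field.

**Lemma 2.1.** *No nonzero vector of $\mathcal S(\tilde H)$ is killed by the maximal ideal of $A_H$. If $O_F$ acts on $H$, then $\mathcal S(\tilde H)$ is torsion-free over $k[\varpi^{\pm1}]$.*

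*Proof.* A nonzero vector is not killed by $x_1^{1/p^j}$ for large $j$. The annihilator of a $\varpi$-eigenvector would be an open ideal stable under $\varpi^{\pm1}$. It would contain the maximal ideal, since $\phi\circ\varpi^j\to0$ for every $\phi$ in that ideal. ∎

**Lemma 2.2.** *Let $\Sigma\subset A_H$ be stable under $p$-th roots. If $\phi\in A_H$ vanishes at all geometric zeros of $\Sigma$, then $\phi\in(\Sigma)+(x)^c$ for every $c$.*

*Proof.* The ring $A_H/(\Sigma)$ is perfect. If $\phi\notin(x)^c$ in this ring, then $\phi^{p^j}\notin(x)^{(c+m)p^j}$ for all $j$. So $\phi$ has positive spectral radius for the $(x)$-adic seminorm. By [Be, Theorem 1.3.1], some bounded multiplicative seminorm is nonzero on $\phi$. It gives a geometric zero of $\Sigma$ at which $\phi\ne0$. ∎

**Lemma 2.3.** *Let $K\subset\operatorname{End}(H)[1/p]$ be a field of degree $\operatorname{ht}H$ over $\mathbb Q_p$. Let $y\in\tilde H(O_C)$ and $\xi\in\tilde H^\vee(O_C)$. If $\psi(\xi(ay))=1$ for all $a\in K$, then $y=0$ or $\xi=0$.*

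*Proof.* Replacing $a$ by all $p^{-j}a$ shows that $\xi(Ky)=0$. Let $\mathcal V$ be the vector bundle of rank $\operatorname{ht}H$ attached to $H$ on the Fargues–Fontaine curve $X_C$. Dieudonné theory [SW, Theorem A; FF] identifies $y$ and $\xi$ with maps $\mathcal O\to\mathcal V\to\mathcal O(1)$, and the pairing with composition.

The curve $X_C\otimes_{\mathbb Q_p}K$ is integral [FF], and $\mathcal V$ is the direct image of a line bundle on it. If $y\neq0$, then $Ky$ therefore spans the generic fibre of $\mathcal V$, and $\xi=0$. ∎

## 3. The Weil representation

This section is essentially contained in [Sh]. We give proofs in the form needed.

Let $\mathbb H$ be a $p$-divisible group with a perfect alternating pairing, of height $2h$ and hence of dimension $h$. Put
$$X=\tilde{\mathbb H},\qquad \Lambda=T\mathbb H,\qquad \mathcal R=\mathcal O(\mathbb H).$$
A *Heisenberg representation* of $X$ is a $k$-vector space $W$ with automorphisms $U(x)$ of $W\otimes R$, functorial in $k$-algebras $R$ and points $x\in X(R)$, such that
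$$U(x)U(y)=\psi(\tfrac12\langle x,y\rangle)\,U(x+y).$$
Since $\Lambda$ is Cartier dual to $\mathbb H$, its action makes $W$ a torsion $\mathcal R$-module. For a finite subgroup $Q\subset\mathbb H$, let $W_Q$ be the subspace killed by the ideal of $Q$. Equivalently, it is the subspace fixed by $Q^\perp\subset\Lambda$. Put $W_n=W_{\mathbb H[p^n]}=W^{p^n\Lambda}$. Then $W=\bigcup W_n$.

**Proposition 3.1.**

1. *There is a unique irreducible Heisenberg representation $\mathcal W$. It has only scalar endomorphisms, $\dim\mathcal W^\Lambda=1$, and every $W$ is isomorphic to $\mathcal W\otimes W^\Lambda$.*
2. *$\mathcal W_Q$ is free of rank one over $\mathcal O(Q)$. The linear dual $\mathcal W^\vee$ is free of rank one over $\mathcal R$.*
3. *If $\mathbb H=H\times H^\vee$, then $\mathcal W\cong\mathcal S(\tilde H)$, and $\mathcal W^\Lambda$ is spanned by $(x_1\cdots x_m)^{-1}$.*

*Proof.* The space $W_n$ is a module over the twisted group algebra of $Z=p^{-n}\Lambda/p^n\Lambda$, whose underlying space is dual to $\mathcal O(Z)$. Consider the annihilator in $\mathcal O(Z)$ of a two-sided ideal. It is stable under conjugation, that is, under multiplication by the characters $\psi\langle x,\cdot\rangle$. By Cartier duality it is an ideal. It is then also stable under translations, so it is zero or everything. Hence the twisted group algebra is a matrix algebra, and its simple module has dimension $p^{2hn}$.

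Define
$$\mathcal W_n=\{\phi\in\mathcal O(p^{-n}\Lambda):\phi(x+\lambda)=\psi(\tfrac12\langle x,\lambda\rangle)\phi(x)\text{ for }\lambda\in\Lambda\},$$
with $U(y)\phi(x)=\psi(\frac12\langle x,y\rangle)\phi(x+y)$. Here $\mathcal R$ acts by multiplication. By descent, $\mathcal W_n$ is free of rank one over $\mathcal O(\mathbb H[p^n])$, so it is the simple module.

The rings $\mathcal O(Q)$ are local and Gorenstein. Hence $(\mathcal W_n)_Q$ is free of rank one over $\mathcal O(Q)$ for $Q\subset\mathbb H[p^n]$. In particular $(\mathcal W_{n+1})_n\cong\mathcal W_n$. The union $\mathcal W$ satisfies (1) and (2).

For (3), let $\tilde H$ act on $\mathcal S(\tilde H)$ by translation, and let $\xi\in\tilde H^\vee$ act by multiplication by $\psi\circ\xi$. This defines a Heisenberg representation. Its $TH^\vee$-invariants are the vectors killed by $(x)$, namely $\mathcal O(TH)\cdot(x_1\cdots x_m)^{-1}$. Translation by $TH$ fixes each $x_i$, so the $\Lambda$-invariants form the stated line. ∎

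By uniqueness, $\mathcal W$ depends only on $X$, and not on the self-dual lattice $\Lambda$. Each symplectic quasi-isogeny $g$ has an operator $M_g$, unique up to a scalar, with $M_gU(x)M_g^{-1}=U(gx)$. If $g\Lambda=\Lambda$, then $M_g$ is $\mathcal R$-semilinear.

A *Weil action* of a group mapping to $\mathrm{Sp}(X)$ is a smooth action by such operators. Two Weil actions differ by a smooth character, so they agree on pro-$p$ subgroups.

**Lemma 3.2.** *Suppose that $(g-1)\Lambda\subset p^n\Lambda$ and that $M_g$ fixes $\mathcal W^\Lambda$. Then $M_g$ acts on $\mathcal W_n$ as multiplication by*
$$c_g(x)=\psi(\tfrac12\langle gx,x\rangle)\in\mathcal O(\mathbb H[p^n]).$$
*In particular it acts trivially on $\mathcal W_n$ if $(g-1)\Lambda\subset p^{2n}\Lambda$.*

*Proof.* Up to a scalar, $M_g\phi(x)=\phi(g^{-1}x)$. Since $g^{-1}x-x\in\Lambda$, this equals $c_g(x)\phi(x)$. The scalar is $1$ because $c_g(0)=1$. ∎

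Two examples follow by direct substitution in the model $\mathcal S(\tilde H)$.

* The natural action of the quasi-isogenies of $H$ is a Weil action. An automorphism $g$ of $H$ acts on $\mathcal W^\Lambda$ by $\det(g\mid\operatorname{Lie}H)$. Smoothness follows from Lemma 3.2.
* Suppose a finite-dimensional $\mathbb Q_p$-vector space $N$ acts by $(y,\xi)\mapsto(y,\xi+\beta_by)$, with $\beta_b$ linear in $b\in N$. Its unique Weil action is multiplication by $\psi(-\frac12\langle y,\beta_by\rangle)$.

## 4. Finiteness

Let $\mathbb L\subset\operatorname{End}(\mathbb H)[1/p]$ be a commutative algebra of degree $2h$, on which the adjoint involution $*$ acts nontrivially. We consider two cases.

* **(E)** $\mathbb L$ is a field. Let $I_a\subset\mathcal R$ be the ideal of $\mathbb H[p^a]$.
* **(S)** $\mathbb H=H\times H^\vee$ and $\mathbb L=K\times K$, where $K$ is a field of degree $h$ and $O_K$ acts on $H$. Let $I_a$ and $I'_a$ be the ideals of $H[p^a]\times H^\vee$ and $H\times H^\vee[p^a]$.

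We have $I_{a+1}\subset I_a^3$ in both cases, and likewise for $I'_a$. For $n\geq1$ put
$$\Gamma_n=\{g\in\mathbb L:gg^*=1,\ (g-1)\Lambda\subset p^n\Lambda\}\cong\mathbb Z_p^h .$$

**Lemma 4.1.** *Fix $c\geq1$. For large $n$, the ideal of $\mathcal O(\mathbb H[p^n])$ generated by the $c_g-1$, for $g\in\Gamma_n$, contains the image of $I_{n-c}$ in case (E), and of $I_{n-c}I'_{n-c}$ in case (S).*

*Proof.* For $a\in\mathbb L$ with $a^*=-a$, put $\phi_a(x)=\psi(\frac12\langle ax,x\rangle)-1$. These functions are stable under $p$-th roots, since $\phi_{a/p}^p=\phi_a$. If $a^*=a$, then $\langle ax,x\rangle=0$ identically. By Lemma 2.3, the common geometric zeros of the $\phi_a$ are therefore $\{0\}$ in case (E), and the two axes $\tilde H\cup\tilde H^\vee$ in case (S).

Pull back along the faithfully flat map $\Lambda\to\mathbb H[p^n]$ given by $x\mapsto p^{-n}x$. The ideal $I_{n-c}$, respectively $I_{n-c}I'_{n-c}$, becomes a finitely generated ideal of $\mathcal O(\Lambda)$ that is independent of $n$. Its generators lift to functions on $X$ vanishing on the zero set just found. By Lemma 2.2 it lies in $(\phi_{a_1},\dots,\phi_{a_l})$ for a fixed finite list of $a_i$.

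For large $n$, the element $b=p^{2n}a_i$ satisfies $b\Lambda\subset p^n\Lambda$. Then $g=b+\sqrt{1+b^2}$ lies in $\Gamma_n$, and $\langle gx,x\rangle=\langle bx,x\rangle$. So $c_g-1$ pulls back to $\phi_{a_i}$. Faithful flatness gives the assertion. ∎

**Proposition 4.2.** *In case (E), $\mathcal W^\vee$ is free of finite rank over $k[[\Gamma_n]]$ for large $n$.*

*Proof.* Choose an $\mathcal R$-generator $w$ of $\mathcal W^\vee$ and a basis $g_1,\dots,g_h$ of $\Gamma_n$. Write $g_iw=u_iw$ and put $\mathfrak q=(u_1-1,\dots,u_h-1)$. Modulo $I_n$, each $g\in\Gamma_n$ acts by $c_g^{-1}$. So $\mathfrak q$ is proper, and Lemma 4.1 gives
$$I_{n-1}\subset\mathfrak q+I_n\subset\mathfrak q+I_{n-1}^3 .$$
By Nakayama's lemma, $I_{n-1}\subset\mathfrak q$. The $u_i-1$ are therefore a system of parameters in the regular ring $\mathcal R$, and
$$\operatorname{gr}_{\mathfrak q}\mathcal R=(\mathcal R/\mathfrak q)[T_1,\dots,T_h].$$

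Since $(g_i-1)\mathcal R\subset I_n\subset\mathfrak q^3$, we have $(g_i-1)\mathfrak q^j\subset\mathfrak q^{j+2}$. Thus, for $\phi\in\mathfrak q^j$,
$$(g_i-1)(\phi w)\equiv(u_i-1)\phi w\pmod{\mathfrak q^{j+2}w}.$$
So $g_i-1$ acts as $T_i$ on $\operatorname{gr}_{\mathfrak q}\mathcal W^\vee$, which is therefore finite free over $\operatorname{gr}k[[\Gamma_n]]$. By completeness, $\mathcal W^\vee$ is finite free. ∎

In case (S), write $\Lambda=\Lambda_1\oplus\Lambda_2$, and let $t\in K^\times$ act on $X$ by $(t,t^{-1})$ and naturally on $\mathcal W=\mathcal S(\tilde H)$.

**Lemma 4.3.** *Let $t\in O_K$ be a nonzero nonunit, let $\lambda\in k^\times$, and let $\Lambda'=\Lambda_1'\oplus\Lambda_2'$, where $\Lambda_i'=c_i\Lambda_i$ with $0\neq c_i\in O_K$. If $v=(t-\lambda)w$ is fixed by $\Lambda'$, then so are $w$ and $tw$.*

*Proof.* The vector $w$ is fixed by $t^j\Lambda_1'$ for some $j\ge0$. If $j>0$, the identity $w=t^{-1}(\lambda w+v)$ shows that it is fixed by $t^{j-1}\Lambda'_1$. So it is fixed by $\Lambda_1'$. The identity $\lambda w=tw-v$ treats $\Lambda_2'$ in the same way. ∎

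**Proposition 4.4.** *In case (S), let $z\in p^3O_K^\times$ and $\lambda\in k^\times$. Then $\mathcal W/(z-\lambda)\mathcal W$ is an admissible representation of $\Gamma_1$.*

*Proof.* It suffices to show that the $\Gamma_1$-invariants are finite-dimensional. For $a,b\ge0$, let $\mathcal W_{a,b}$ be the finite-dimensional space killed by $I_a+I'_b$. It is the space fixed by $p^b\Lambda_1\oplus p^a\Lambda_2$, so $z\mathcal W_{a,b}=\mathcal W_{a-3,b+3}$ for $a\geq3$.

Represent an invariant class by $v\in\mathcal W_{a,b}$ with $a+b$ minimal. Applying a power of $\lambda^{-1}z$, we may assume $|a-b|\le3$. Put $n=\max(a,b)$. We show that $n$ is bounded.

Suppose $n$ is large. For $g\in\Gamma_n$ we have $(c_g-1)v=(z-\lambda)w$ for some $w$. By Lemma 4.3, both $w$ and $zw$ lie in $\mathcal W_{a,b}$. Hence $zw\in\mathcal W_{a-3,b}$ and $w\in\mathcal W_{a,b-3}$. It follows that
$$I_{a-3}I'_{b-3}\,(c_g-1)v=0 .$$
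Lemma 4.1 with $c=6$ now shows that $(I_{a-3}I'_{b-3})^2$ kills $v$. So $I_{a-2}I'_{b-2}$ kills $v$.

The module $\mathcal W_{a,b}$ is isomorphic to $\mathcal O(H[p^a])\otimes_k\mathcal O(H^\vee[p^b])$. In such a tensor product, the annihilator of $I_{a-2}I'_{b-2}$ is the sum of the annihilators of the two ideals. Thus
$$v\in\mathcal W_{a-2,b}+\mathcal W_{a,b-2}.$$
Apply $\lambda z^{-1}$ to the first summand. This does not change the class, and gives a representative in $\mathcal W_{a+1,b-2}$, contradicting minimality. ∎

The next lemma gives nonvanishing and lower bounds.

**Lemma 4.5.** *Let $\Delta$ be a finite cyclic group of symplectic automorphisms of $\mathbb H$, of order prime to $p$, with a Weil action. Suppose a faithful character of $\Delta$ occurs in $\operatorname{Lie}\mathbb H$. Let $\mathbb H[p^{n-1}]\subset Q\subsetneq\mathbb H[p^n]$ be $\Delta$-stable. As $n\to\infty$, every character of $\Delta$ has multiplicity $\gg p^{2hn}$ in $\mathcal W_n/\mathcal W_Q$.*

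*Proof.* For stable finite subgroups $Q'\subset Q''$, we have $\mathcal O(Q'')\cong\mathcal O(Q')\otimes\mathcal O(Q''/Q')$ as representations of $\Delta$. By Proposition 3.1(2), the dual of $\mathcal W_n/\mathcal W_Q$ is therefore $\mathcal O(\mathbb H[p])^{\otimes(n-1)}$ tensored with a nonzero representation.

Now $\mathcal O(\mathbb H[p])$ contains the trivial character and a faithful one. So its $|\Delta|$-th tensor power contains the regular representation. Tensoring the regular representation with any other gives a multiple of it. ∎

## 5. Derived ordinary parts

Let $N\cong\mathbb Q_p^\ell$, and let $N_j=p^{-j}\mathbb Z_p^\ell$. The ring $S=\bigcup_jk[[N_j]]$ is perfect and acts on every smooth representation of $N$. Put
$$H_i(N,V)=\operatorname{Tor}_i^S(k,V)\cong\varinjlim_{\rm cores}H^{\ell-i}(N_j,V).$$
These groups vanish for $i>\ell$, so $H_\ell(N,-)$ is left exact.

Suppose $N$ is the unipotent radical of a parabolic subgroup $P=MN$ of $G$. For admissible $V$, the group $H_i(N,V)$ is a character twist of Emerton's $H^{\ell-i}\mathrm{Ord}_P(V)$; see [Em] and [Ha2, §2.1]. By Heyer [He], these groups compute the left adjoint of derived parabolic induction. There is thus a spectral sequence
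$$\operatorname{Ext}^a_M(H_b(N,V),V')\Longrightarrow\operatorname{Ext}^{a+b}_G(V,\operatorname{Ind}_P^GV').\tag{5.1}$$

**Lemma 5.1.** *Let $\pi$ be an admissible representation of $\mathrm{GL}_r(D)$ with no one-dimensional subrepresentation. Suppose that $H_{\ell}(N,\pi)=0$ for the unipotent radical $N\cong\mathbb Q_p^\ell$ of every maximal proper parabolic subgroup. Then every irreducible subrepresentation of $\pi$ is supersingular.*

*Proof.* By [AHHV], an irreducible admissible representation is supersingular, one-dimensional, or a quotient of a proper parabolic induction of an admissible representation. In the last case it has a nonzero ordinary part, by Emerton's adjunction [Em]. Left exactness excludes this. ∎

**Proposition 5.2.** *Put $A=A_H$ and $m=\dim H$. Let $N$ act on $\mathcal S(\tilde H)$ through a continuous homomorphism $c:N\to A^\times$. Let $\mathfrak b$ be an ideal containing all $c(b)-1$, with $A/\mathfrak b$ perfect. Suppose $\mathfrak b$ vanishes at all common geometric zeros of the $c(b)-1$. Then, naturally,*
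$$H_i(N,\mathcal S(\tilde H))\cong H^{m-i}_{(x)}(A/\mathfrak b).$$

*Proof.* Perfect algebras over a perfect ring are Tor-independent [BS, Lemma 3.16]. Hence $k\otimes_S^{\mathbf L}A$ is the perfect ring $A'=A/(c(b)-1:b\in N)$. Since $\mathcal S(\tilde H)=R\Gamma_{(x)}(A)[m]$, we get
$$k\otimes^{\mathbf L}_S\mathcal S(\tilde H)=R\Gamma_{(x)}(A')[m].$$

The cohomology modules of this complex are $(x)$-power torsion. By Lemma 2.2 they are modules over $A''=A/\mathfrak b$. Tor-independence also gives $A''\otimes^{\mathbf L}_{A'}A''=A''$. So applying $-\otimes^{\mathbf L}_{A'}A''$ does not change the complex, and identifies it with $R\Gamma_{(x)}(A'')[m]$. ∎

## 6. Proof of Theorem A

Take $\mathbb H=H^r\times(H^\vee)^r$, so that $\mathcal W=V$ and $h=rsd$. Let $K/F$ be unramified of degree $rs$, with $O_K\subset M_r(O_D)$. We are in case (S). Put $\lambda=\chi(\varpi)$.

**Admissibility and dimension.** The representation $\bar V$ is a quotient of $V/(\varpi^{3e}-\lambda^{3e})V$. By Proposition 4.4 and noetherianity of Iwasawa algebras, it is admissible for $O_K^\times$. Hence the dual of $\Theta=\Theta_H(\chi)$ is finitely generated over the Iwasawa algebra of $(1+\varpi O_K)/(1+\varpi O_F)$. So $\Theta$ is admissible, of GK dimension at most $h-d$.

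By Lemma 4.3, the image of $\mathcal W_j$ in $\bar V$ is $\mathcal W_j/(\varpi-\lambda)\mathcal W_Q$, where
$$Q=H^r[p^j]\times(H^\vee)^r[p^j\varpi^{-1}].$$
By Lemma 4.5, its $\chi$-eigenspace for $\mu_{q-1}$ has dimension $\gg p^{2hj}$. By Lemma 3.2 it is fixed by $1+p^{2j}M_r(O_D)$. Thus $1+\varpi O_F$ acts through a $p$-group of order at most $p^{2dj}$, and its invariants have dimension $\gg p^{2j(h-d)}$. The GK dimension is therefore $h-d$.

**No characters.** Write the scalar $\varpi$ as $t_1t_2$, with $t_1=\operatorname{diag}(\varpi,1,\dots,1)$. By Lemma 2.1, $V=\mathcal S(\tilde H)\otimes\mathcal S(\tilde H^{r-1})$ is flat over $k[t_1^{\pm1},t_2^{\pm1}]$. So $\bar V$ is flat over $k[t_1^{\pm1}]$, and $t_1$ has no eigenvector in it.

**Ordinary parts.** Let $N=M_{r_1\times r_2}(D)$, with $r_1+r_2=r$. By Proposition 3.1 we may use the model
$$V\cong\mathcal S(Y_1\times Y_2),\qquad Y_1=(\tilde H^\vee)^{r_1},\quad Y_2=\tilde H^{r_2}.$$
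In it, $b\in N$ acts as multiplication by $\psi(\pm\xi(by))$. By Lemma 2.3, applied to a maximal subfield of $D$, the common zeros of these functions minus $1$ are the two axes.

Write $Y_i=\operatorname{Spf}A_i$. Proposition 5.2 applies with $A/\mathfrak b=A_1\times_kA_2$. We obtain
$$H_i(N,V)=H_{(x)}^{m-i}(A_1\times_kA_2),\qquad 0\to A_1\times_kA_2\to A_1\oplus A_2\to k\to0,\tag{6.1}$$
where $m=r_1(ds-n)+r_2n$. Both $Y_i$ have positive dimension, so $H_i(N,V)=0$ for $i\ge m$.

The dimension of $N$ is $\ell=r_1r_2ds^2$. It exceeds $m$ unless $G=\mathrm{GL}_2(F)$, in which case $\ell=m$. From $0\to V\to V\to\bar V\to0$ we get
$$H_\ell(N,\Theta)\subset H_\ell(N,\bar V)=\ker\big(\varpi-\lambda\mid H_{\ell-1}(N,V)\big).\tag{6.2}$$
This is zero when $\ell>m$.

Now let $G=\mathrm{GL}_2(F)$. Proposition 3.1 gives a Fourier isomorphism
$$\mathcal S(\tilde H)\cong\mathcal S(\tilde H^\vee)\otimes\nu.\tag{6.3}$$
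Here $t\in F^\times$ acts on $\tilde H^\vee$ by $t^{-1}$, and $\nu$ is a character. Comparing the actions on the line of $\Lambda$-invariants gives, for units $t$,
$$\nu(t)=\det(t\mid\operatorname{Lie}H)\det(t\mid\operatorname{Lie}H^\vee)=\varepsilon(t).$$
By (6.1) and Lemma 2.1, $H_{\ell-1}(N,V)$ contains a line on which the centre acts by $\nu$, and the quotient is torsion-free over $k[\varpi^{\pm1}]$. By (6.2), $H_\ell(N,\Theta)=0$ unless $\chi=\nu$. Our hypothesis excludes this, and Lemma 5.1 completes the proof. ∎

## 7. Proof of Theorem B(1)–(3)

If $\rho$ is irreducible, it is induced from a character $\theta$ of the unramified quadratic extension $L/F$. If $\rho=\chi_1\oplus\chi_2$, put $L=F\times F$ and $\theta=\chi_1\otimes\chi_2$. Write $z\mapsto\bar z$ for the involution of $L$, and put
$$L^1=\{z\in O_L^\times:z\bar z=1\},\qquad \mathcal G=\{(g,z)\in\mathrm{GL}_2(F)\times O_L^\times:\det(g)z\bar z=1\}.$$
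For $i=0,1$, let $\mathcal G_i$ be the stabilizer of $\mathfrak l_i=O_Fe_1\oplus\varpi^iO_Fe_2$.

Let $\mathcal T$ be the set of the $2f$ ring homomorphisms $\tau:O_L\to k$. A *type* is a family of integers $a_\tau\ge0$ with $a_\tau+a_{\bar\tau}=e$. Put $\kappa_a=\prod_\tau\tau^{a_\tau}$. This character of $O_L^\times$ equals $\varepsilon$ on $O_F^\times$.

### 7.1. The construction for irreducible $\rho$

A $p$-divisible group of height $2d$ with an $O_L$-action is determined by the multiplicities $a_\tau\in[0,e]$ in its Lie algebra, and all multiplicities occur. Indeed, its covariant Dieudonné module is a sum of rank one modules $\mathbb D_\tau$, and Verschiebung maps $\mathbb D_{\tau^p}$ onto $\varpi^{a_\tau}\mathbb D_\tau$.

Fix such a group $\mathcal E$ whose multiplicities form a type $a^0$. It is conjugate-linearly isomorphic to its dual. By Hilbert 90 we can rescale the isomorphism to get a perfect *symmetric* pairing with $(zx,y)=(x,\bar zy)$. Put
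$$X=\tilde{\mathcal E}\otimes_FF^2,\qquad\langle x\otimes v,y\otimes w\rangle=(\det(v,w)x,y).$$
The group $\mathcal G$ acts symplectically, by $x\otimes v\mapsto zx\otimes gv$.

Given a type $a$, solve $c_{\tau^p}-c_\tau=a_\tau-a^0_\tau$ in integers. The lattice $\bigoplus\varpi^{c_\tau}\mathbb D_\tau$ defines a group $\mathcal E_a$ of type $a$, with universal cover $\tilde{\mathcal E}$. The sum $c_\tau+c_{\bar\tau}$ is independent of $\tau$. After shifting all the $c_\tau$, it equals $-i$ with $i\in\{0,1\}$.

Then $\mathbb H_a=\mathcal E_a\otimes_{O_F}\mathfrak l_i$ is self-dual, and its Tate module $\Lambda_a\subset X$ is stable under $\mathcal G_i$. Both values of $i$ occur, because replacing one pair $(a_\tau,a_{\bar\tau})$ by $(a_\tau-1,a_{\bar\tau}+1)$ changes $i$.

**Lemma 7.1.** *There is a unique Weil action of $\mathcal G$ such that, for every type $a$,*
$$(g,z)\in\mathcal G_i\ \text{ acts on }\ \mathcal W^{\Lambda_a}\ \text{ by }\ \kappa_a(z).\tag{7.1}$$

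*Proof.* For each $a$, condition (7.1) defines a Weil action of $\mathcal G_i$. Consider an element $(\operatorname{diag}(t,t'),z)$ with $t,t'$ units, in the model $\mathcal S(\tilde{\mathcal E}e_1)$. Its natural action on $\mathcal W^{\Lambda_a}$ is by $\kappa_a(tz)=\varepsilon(t)\kappa_a(z)$. So on this diagonal subgroup, the action defined by (7.1) is the natural one twisted by $\varepsilon(t)^{-1}$. This is independent of $a$.

Each of $\mathcal G_0$, $\mathcal G_1$ and $\mathcal G_0\cap\mathcal G_1$ is generated by that diagonal subgroup and pro-$p$ subgroups. Hence all these actions agree wherever two are defined. Finally, the action on the Bruhat–Tits tree shows that $\mathcal G$ is the amalgam of $\mathcal G_0$ and $\mathcal G_1$ over their intersection. ∎

Define
$$\Pi^0=(\mathcal W\otimes\theta^{-1}(z))^{L^1}.$$
This is a representation of $\mathcal G/L^1=G^0=\{g:\det g\in O_F^\times\}$. A scalar $t\in O_F^\times$ lifts to $(t,t^{-1})$, so it acts by $\varepsilon^{-1}(t)\theta(t)=(\varepsilon^{-1}\det\rho)(t)$. Let all of $F^\times$ act by $\varepsilon^{-1}\det\rho$, and put
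$$\Pi(\rho)=\operatorname{Ind}_{F^\times G^0}^G\Pi^0 .$$
The isogeny class of $\mathcal E$ is unique, and its pairing is unique up to $F^\times$. Rescaling the pairing conjugates $\Pi^0$ by a diagonal matrix. So $\Pi(\rho)$ does not depend on these choices.

### 7.2. Size and ordinary parts

Let $L'\subset M_2(F)$ be a ramified quadratic field. Then $\mathbb L=L\otimes_FL'$ is a field of degree $4d$, and we are in case (E) with $h=2d$.

Let $P$ be the pro-$p$ part of $L^1$, and let $P'\cong\mathbb Z_p^d$ be open in the norm-one group of $L'$. The group $P\times P'$ contains $\Gamma_j$ for large $j$. By Proposition 4.2, the dual of $\Pi^0$ is finitely generated over $k[[P']]$. So $\Pi(\rho)$ is admissible, of GK dimension at most $d$.

Let $\mathcal W_\theta$ be the $\theta$-eigenspace of $\mu_{q+1}\subset L^1$, so that $\Pi^0=\mathcal W_\theta^P$. By Lemma 4.5, $\dim(\mathcal W_\theta\cap\mathcal W_j)\gg p^{4dj}$. The group $P$ acts on this space through a quotient of order $O(p^{2dj})$. As in §6, the GK dimension is exactly $d$.

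In the model $\mathcal S(\tilde{\mathcal E}e_2)$, the group $L^1$ acts naturally, by (7.1). An element $b\in N=F$ acts by $\psi(\pm\frac12(by,y))$. If $b\in L$ satisfies $\bar b=-b$, then $(by,y)=0$ by symmetry. So Lemma 2.3 shows that $y=0$ is the only common zero.

Lemmas 2.1 and 2.2 now give $\mathcal W^N=0$. Proposition 5.2 shows that $H_*(N,\mathcal W)$ is a single copy of $k$, with trivial $L^1$-action. Since $\rho$ is irreducible, $\theta$ is nontrivial on $\mu_{q+1}$. Therefore
$$H_*(N,\mathcal W_\theta)=0 .$$
By left exactness and Lemma 5.1, every irreducible subrepresentation of $\Pi(\rho)$ is supersingular.

If $F(\zeta_p)\ne L$, then $P$ is torsion-free. By Proposition 4.2, $\mathcal W^\vee$ is a maximal Cohen–Macaulay module over the regular local ring $k[[P\times P']]$, so it is free. The Koszul complex for $P$ is then a finite $N$-equivariant resolution of $\Pi^0$ by sums of copies of $\mathcal W_\theta$. Hence $H_*(N,\Pi(\rho))=0$, and (5.1) gives the vanishing of Ext.

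Together with Theorem A, this proves (1)–(3), except for the assertions about weights.

### 7.3. Serre weights

We use the explicit description of $W(\rho)$ in [BDJ, Sc]; see also [GLS]. It is normalized so that the weights have central character $\varepsilon^{-1}\det\rho$. The set consists of the representations
$$\sigma=(\eta\circ\det)\otimes\bigotimes_{\tau\in J}(\operatorname{Sym}^{r_\tau}k^2)^\tau,\qquad0\le r_\tau\le p-1,$$
of $\mathrm{GL}_2(O_F)$ with the following properties. The set $J\subset\mathcal T$ contains exactly one element of each pair $\{\tau,\bar\tau\}$. Moreover, for some type $a$ with $a_\tau\geq1$ for all $\tau\in J$,
$$\theta(z)=\eta(z\bar z)\,\kappa_a(z)\prod_{\tau\in J}\tau(z)^{r_\tau}\qquad(z\in O_L^\times).\tag{7.2}$$

Fix such data. We first put the split case in the same form as §7.1. Let $n$ be the sum of the $a_\tau$ over the first factor of $L$. If $n\in\{0,d\}$, then $\sigma\subset\pi_n$ by Frobenius reciprocity.

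Otherwise, choose $H$ in the class $H_n$ with multiplicities $a_\tau$. Put $\mathcal E_a=H\times H^\vee$ and $i=0$. Let $(g,z_1,z_2)\in\mathcal G_0$ act on $\mathcal W=\mathcal S(\tilde H^2)$ through $gz_1$, twisted by $\varepsilon(z_2)$. Then (7.1) holds. The restriction of $\pi_n$ to $\mathrm{GL}_2(O_F)$ is $(\bar V\otimes\theta^{-1})^{L^1}$.

**Embedding in $\mathcal W$.** In both cases, take $\mathcal R=\mathcal O(\mathbb H_a)$. For $\tau\in J$, let $\ell_\tau\subset\operatorname{Lie}\mathcal E_a$ be the line on which $O_L$ acts through $\tau$. Put $E_\tau=\ell_\tau\otimes\mathfrak l_i\subset\operatorname{Lie}\mathbb H_a$.

Choose coordinates of $\mathcal R$ that are eigenvectors for the Teichmüller group $\mu_L\subset O_L^\times$. Take them to consist of pairs $x_\tau,y_\tau$ dual to $E_\tau$, and of further coordinates $u$ whose differentials vanish on $\bigoplus E_\tau$. Let $\mathfrak b$ be generated by the $u$ and by the ideals $(x_\tau,y_\tau)^p$.

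A monomial outside $\mathfrak b$ has $\mu_L$-weight $\prod_{\tau\in J}\tau^{-b_\tau}$, with $0\le b_\tau<p$. By uniqueness of base $p$ expansions, this equals $\tau_0^{-1}$ for some $\tau_0\in\mathcal T$ only if the monomial is $x_{\tau_0}$ or $y_{\tau_0}$.

The group $\mathcal G_i$ commutes with $\mu_L$ and preserves each $E_\tau$. It therefore sends each $u$ into $\mathfrak b$, and acts linearly on $x_\tau,y_\tau$ modulo $\mathfrak b$. So $\mathfrak b$ is $\mathcal G_i$-stable. The same argument, applied to the endomorphism $[\varpi]$, shows that $\mathfrak b$ contains the ideal of $\mathbb H_a[\varpi]$.

By Proposition 3.1(2) and (7.1), the subspace $\mathcal W[\mathfrak b]$ killed by $\mathfrak b$ has a $\mathcal G_i$-stable filtration with graded representation
$$\kappa_a\otimes\bigoplus_{0\le b_\tau<p}\ \bigotimes_{\tau\in J}\operatorname{Sym}^{b_\tau}E_\tau .$$

The cyclic group $\Delta=\mu_L\cap L^1$ has order $q+1$ if $L$ is a field, and $q-1$ otherwise. Up to the fixed twist $\kappa_a$, it acts on the summands with exponents $\sum_{j=0}^{f-1}\pm b_jp^j$, where the signs depend only on $J$. These exponents are $q$ distinct consecutive integers. They are distinct modulo $q+1$. Modulo $q-1$ only the two extremes coincide, and these are excluded when $1\le r_\tau\le p-2$.

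The summand with $b_\tau=r_\tau$ is therefore a full $\Delta$-eigenspace of $\mathcal W[\mathfrak b]$, and hence a subrepresentation. By (7.2), its twist by $\theta^{-1}$ is $\sigma$, with $L^1$ acting trivially. Since $\mathcal G_i/L^1$ is conjugate in $G$ to $\mathrm{GL}_2(O_F)$, this finishes the irreducible case.

**Passing to $\bar V$ in the split case.** Suppose that $0\ne v\in\sigma$ and $v=(\varpi-\lambda)w$. The vector $v$ is fixed by $\varpi\Lambda_1\oplus\varpi\Lambda_2$. By Lemma 4.3, so are $w$ and $\varpi w$. Hence $\varpi w$ is fixed by $\Lambda_2$, and $w$ is fixed by $\Lambda_1$. In the notation of §4,
$$I_0\,\varpi w=0,\qquad I_0'\,w=0,\qquad\text{so}\qquad I_0I'_0\,v=0.$$

Some monomial of multidegree $(r_\tau)$ does not kill $v$, and all $r_\tau\ge1$. So $J$ lies in a single factor of $L$, say the first. Then $I_0'\subset\mathfrak b$ kills both $v$ and $w$, and therefore $\varpi w\in\mathcal W^{\Lambda_a}$. This makes $v$ invariant under $\mathrm{SL}_2(O_F)$, which is impossible. The other factor is symmetric. Thus $\sigma$ embeds in $\pi_n$. ∎

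## 8. Proof of Theorem B(4)

**Proposition 8.1.** *Let $0<n<d$ and $n<p$.*

1. *If $\chi\ne1,\varepsilon$, then $H^i(F^\times,\mathcal S(\tilde H_n)\otimes\chi^{-1})$ vanishes for $i\ne1$, and has dimension $\binom dn$ for $i=1$.*
2. *If $\varepsilon\ne1$, then $H^{d+1-n}(F^\times,\mathcal S(\tilde H_n))\ne0$.*

*Proof.* Let $Y_n$ be the perfectoid space $\operatorname{Spa}(A_{H_n})\setminus\{0\}$. We use the following facts from [Fa] and [FS, §§II.2–II.3].

* $\tilde H_n$ is the space of sections of $\mathcal O(n)$ on the Fargues–Fontaine curve of $F$.
* $Y_n$ is an $F^\times$-torsor over the space $\mathrm{Div}^n$ of effective divisors of degree $n$.
* Multiplication $Y_1^n\to Y_n$ induces a proper quasi-pro-étale map $\Sigma:(\mathrm{Div}^1)^n\to\mathrm{Div}^n$. It identifies the target with the sheaf quotient by $\mathfrak S_n$.

Let $\chi$ be any character. Let $\mathcal L_n$ be the line bundle on the v-site of $\mathrm{Div}^n$ obtained by descending $\mathcal O\otimes\chi^{-1}$.

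*Step 1: reduction to $\mathrm{Div}^n$.* Cover $Y_n$ by the affinoids on which a given coordinate has the largest absolute value. The Čech complex decomposes according to monomials. It gives an exact triangle
$$\mathcal S(\tilde H_n)[-n]\to A_{H_n}\to R\Gamma(Y_n,\mathcal O),$$
and likewise after taking the product with a profinite set. The element $\varpi^{-1}$ acts topologically nilpotently on the maximal ideal of $A_{H_n}$, so that ideal contributes no $F^\times$-cohomology. We get a triangle
$$R\Gamma(F^\times,\mathcal S(\tilde H_n)\otimes\chi^{-1})[-n]\to R\Gamma(F^\times,\chi^{-1})\to R\Gamma(\mathrm{Div}^n,\mathcal L_n).\tag{8.1}$$

*Step 2: the case $n=1$, with base change.* Choose a Lubin–Tate coordinate with $[\varpi]x=x^q$. Then $R\Gamma(\mathrm{Div}^1,\mathcal L_1)$ is the cohomology of the perfect Lubin–Tate $(\varphi,\Gamma)$-module of $\chi$. By tilting and Artin–Schreier theory, it is $R\Gamma(G_F,\chi)$. We claim that for affinoid perfectoid $\operatorname{Spa}R$ over $k$,
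$$R\Gamma(\mathrm{Div}^1\times\operatorname{Spa}R,\mathcal L_1)=R\Gamma(G_F,\chi)\otimes_kR.\tag{8.2}$$

The space $Y_1\times\operatorname{Spa}R$ is the punctured perfectoid open disc, which has no higher $\mathcal O$-cohomology. Its functions are the series $\sum_{i\in\mathbb Z[1/p]}a_ix^i$ with $|a_i|t^i\to0$ for every $0<t<1$. Filter them by the series with positive exponents and the series with nonnegative exponents.

The positive part has no $F^\times$-cohomology, as in Step 1. The constants contribute $R\Gamma(F^\times,\chi^{-1})\otimes R$. On the last quotient, $\varpi-\chi(\varpi)$ is injective. Summing coefficients along the orbits $iq^{\mathbb Z}$, weighted by powers of $\chi(\varpi)$, identifies its cokernel with
$$\big(\mathcal S(\tilde H_1)/(\varpi-\chi(\varpi))\big)\,\widehat\otimes_kR.$$
When those sums vanish, the partial sums provide a preimage, continuously in the series. The exact functor $-\,\widehat\otimes_kR$ on discrete vector spaces commutes with continuous cochains of $O_F^\times$. Comparison with (8.1) for $n=1$ proves (8.2).

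*Step 3: symmetric powers.* We have $\Sigma^*\mathcal L_n=\mathcal L_1^{\boxtimes n}$. By (8.2), its cohomology is $R\Gamma(G_F,\chi)^{\otimes n}$.

Over a strictly totally disconnected base, $\Sigma$ is affinoid. So the higher direct images of $\Sigma^*\mathcal L_n$ vanish. The quotient property gives $\mathcal L_n=(\Sigma_*\Sigma^*\mathcal L_n)^{\mathfrak S_n}$. Since $n<p$,
$$R\Gamma(\mathrm{Div}^n,\mathcal L_n)=\big(R\Gamma(G_F,\chi)^{\otimes n}\big)^{\mathfrak S_n}.$$

If $\chi\neq1,\varepsilon$, this is $\bigwedge^nH^1(G_F,\chi)[-n]$, where $\dim H^1(G_F,\chi)=d$. The middle term of (8.1) vanishes, and (1) follows.

If $\chi=1\ne\varepsilon$, the last term of (8.1) lies in degrees at most $n$. Since $H^{d+1}(F^\times,k)\ne0$, assertion (2) follows. ∎

Now assume the hypotheses of Theorem B(4). Put $H=H_n$ and $\chi=\chi_1\chi_2^{-1}\varepsilon$, so that $\chi\notin\{1,\varepsilon,\varepsilon^2\}$. Since $p>2d$, the character $\varepsilon$ is ramified and $1+\varpi O_F\cong\mathbb Z_p^d$.

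**The character in (6.3) is $\nu=\varepsilon$.** By Proposition 8.1(2) for $H^\vee$, the representation $\mathcal S(\tilde H)\otimes\nu^{-1}$ has cohomology in degree $n+1\ge2$. By part (1), $\nu\in\{1,\varepsilon\}$. We already know that $\nu=\varepsilon$ on units, so $\nu=\varepsilon$.

**The complex $R\Gamma(F^\times,V\otimes\chi^{-1})$ is $\Theta_H(\chi)[-1]$.** Let $K\subset M_2(F)$ be unramified quadratic. Apply Proposition 8.1(1) over $K$ to $H^2$, which has dimension $2n<p$. No extension of $\chi$ to $K^\times$ is trivial or cyclotomic, because $\chi\ne1,\varepsilon^2$.

Hence the $\chi$-eigenspace of $\mu_{q-1}$ in $\bar V$ has no higher cohomology for the pro-$p$ group $1+\varpi O_K$. It is therefore injective for that group, and so also for $1+\varpi O_F$. This proves the claim.

**The $N$-homology.** Cohomology of the centre $F^\times$ is computed by a finite Koszul complex on a $\mu_{q-1}$-eigenspace. So there is a $T$-equivariant spectral sequence
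$$H^a(F^\times,H_b(N,V)\otimes\chi^{-1})\Longrightarrow H_{b+1-a}(N,\Theta_H(\chi)).$$
By (6.1) and (6.3), $H_*(N,V)$ is built from three pieces, on which $\operatorname{diag}(t,t')$ acts as follows.

| Degree | Piece | Action |
|---|---|---|
| $n$ | $\mathcal S(\tilde H)$ | through $t$ |
| $d-n$ | $\mathcal S(\tilde H)$ | through $t'$, twisted by $\varepsilon(t)$ |
| $d-1$ | $k$ | by $\varepsilon(t)$ |

The third piece contributes nothing, since $\chi\ne\varepsilon$. Proposition 8.1(1) applies to the first two, with the characters $\chi$ and $\chi\varepsilon^{-1}$. Each contributes only for $a=1$, with dimension $\binom dn$. The torus acts on these contributions by $\chi(t)$ and by $\varepsilon(t)(\chi\varepsilon^{-1})(t')$, respectively.

Now twist by $\chi_2\varepsilon^{-1}\circ\det$. We find that $H_*(\,N,\pi_n)$ consists of
$$(\chi_1\otimes\chi_2\varepsilon^{-1})^{\oplus\binom dn}\ \text{ in degree }n,\qquad(\chi_2\otimes\chi_1\varepsilon^{-1})^{\oplus\binom dn}\ \text{ in degree }d-n .$$
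These are the inducing characters of $\pi_0$ and $\pi_d$, and they are distinct.

Distinct characters of $T$ have no Ext groups. The self-Ext algebra of a character is exterior on $2d+2$ generators. So (5.1) has at most one nonzero row, and gives the stated dimensions. ∎
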